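\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\U}{\mathcal U}

\title[Generic Singularities of Space CSF]{Generic Singularities of Curve Shortening Flow in Higher Codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\geq3$, an open and dense set of smooth closed immersed curves in $\R^n$ develop a Type~I singularity and become asymptotically circular under Curve Shortening flow. This confirms the analog of Huisken's generic singularities conjecture for space curves. Q.~Sun obtained the same conclusion for curves with a one-to-one convex projection, and hence after a perturbation into $\R^{n+2}$.

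The proof shows that every Type~II singularity is formed by finitely many Grim Reapers, whose positions and widths can be steered by changing the initial curve.
\end{abstract}
\maketitle

\section{Introduction}
Let $\gamma:S^1\times[0,T)\to\R^n$ be a maximal smooth immersed solution of the Curve Shortening flow (CSF)
\begin{equation}
\gamma_t=\gamma_{ss},\qquad \gamma(\cdot,0)=\gamma_0,
\end{equation}
where $s$ denotes arc-length. We determine what happens at the first singular time $T$ when $\gamma_0$ is generic.

\subsection{Background}
Embedded plane curves shrink to round points, by the theorems of Gage--Hamilton \cite{GH} and Grayson \cite{Gr}. For immersed plane curves the turning number is an obstruction, and a small loop can contract to a cusp in a stable way \cite{An91,AV}. More degenerate planar singularities are studied in \cite{A+}.

In $\R^n$ with $n\geq3$, singularity models are still planar \cite{Alt}, but there is no turning number. One therefore expects a generic flow to stay smooth until it shrinks to a round point. The lecture \cite{Il} lists generic smoothness among three main conjectures on space CSF and attributes it to Huisken and Hamilton. The form considered here is stated in \cite[\S1.4]{Su25}. For embedded surfaces in $\R^3$ the corresponding conjecture was settled in a series of works including \cite{CM12,CCMS,BK}. These use one-sided perturbations and multiplicity one, and neither is available for space curves.

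Convergence to a round point has been known for special classes, such as embedded spherical curves \cite{He} and curves of low entropy \cite{Li}. The result closest to ours is due to Sun \cite{Su24,Su25}, who treats curves with a convex projection (Theorem \ref{thm:sun} below). As an application, he proves the version of the conjecture in which the perturbation may use two extra dimensions. In this paper we prove the conjecture itself.

\subsection{Notation}
Let $\I_n$ be the space of smooth immersions $S^1\to\R^n$ with the $C^\infty$ topology. It is a Baire space. We write $\kappa=\gamma_{ss}$, $k=|\kappa|$ and
\[
r(t)=\sqrt{2T-2t}.
\]
The length is $L(t)$, and $L_T=\lim_{t\to T}L(t)$. The total curvature of an arc $I\subset S^1$ is $\K(I,t)$, and $\K_0=\K(S^1,0)$.

\begin{defi}
The singularity is of \emph{Type~I} if $kr$ is bounded, and of \emph{Type~II} otherwise. The flow is \emph{asymptotically circular} if, for some $p\in\R^n$, the curves $(\gamma(\cdot,t)-p)/r(t)$ converge smoothly to a unit circle of multiplicity one, up to reparameterization. We denote by $\mathcal R_n\subset\I_n$ the set of initial curves of such flows.
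\end{defi}

\begin{thm}[Sun {\cite[Theorem 1.4]{Su25}}]\label{thm:sun}
If an orthogonal projection onto a $2$-plane maps $\gamma_0\in\I_n$ injectively onto a convex curve, then $\gamma_0\in\mathcal R_n$.
\end{thm}

\subsection{Main result}
Curves with such a projection are far from dense; for instance, none is close to a trefoil knot. We show that the conclusion nevertheless holds generically.

\begin{thm}\label{thm:main}
For every $n\geq3$, the set $\mathcal R_n$ is open and dense in $\I_n$. Thus the CSF of a generic closed curve in $\R^n$ stays smooth until it shrinks to a point, develops a Type~I singularity, and becomes asymptotically circular.
\end{thm}

\subsection{Application}
The next corollary replaces $\R^{n+2}$ in \cite[Corollary 1.5]{Su25} by the smallest possible space.

\begin{cor}
Every closed immersed curve in $\R^n$, $n\geq2$, is a $C^\infty$ limit of curves in $\R^{\max\{n,3\}}$ whose flows are asymptotically circular.
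\end{cor}

Plane curves do need the third dimension, because their turning number is preserved.

\subsection{Strategy of our proof}
We describe all singularities, and then show that each kind other than the round point occurs only for a meagre set of initial curves.

\subsection*{Terminology}
The maps $\gamma(\cdot,t)$ converge uniformly to a limit $\gamma_T$ (Lemma \ref{lem:loss}). A \emph{cluster} is a connected component $Z\subset S^1$ of a fiber of $\gamma_T$.

\begin{defi}\label{def:zigzag}
Let $I$ be a closed arc or $S^1$, let $e$ be a unit vector, and let $x=\langle\gamma,e\rangle+\mathrm{const}$. The curve $\gamma|_I$ is an \emph{$\eta$-zigzag with axis $e$ and $m$ tips} if the following hold.
\begin{enumerate}[label=(\roman*)]
\item The function $x$ has exactly $m$ critical points in $I$, all interior and nondegenerate. We call them \emph{tips}.
\item The total curvature of $I$ is at most $m\pi+\eta$.
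\item The tips cut $I$ into \emph{sheets}, and the length of each sheet is at most $1+\eta$ times its \emph{extent}, the oscillation of $x$ on it.
\end{enumerate}
A sheet is \emph{inner} if it joins two tips, and \emph{outer} otherwise.
\end{defi}

\subsection*{Structure of singularities}
\begin{thm}\label{thm:structure}
Let $\gamma$ be any closed CSF in $\R^n$, $n\geq2$. One of the following holds.
\begin{enumerate}[label=(\alph*)]
\item The singularity is of Type~I, the flow shrinks to a point $p$, and along every sequence $t\to T$ the curves $(\gamma-p)/r$ subconverge smoothly to a closed shrinker, possibly multiply covered.
\item The singularity is of Type~II, and each cluster $Z$ has a unit vector $e$ and an integer $m(Z)\geq0$ with the following property. For every $\eta>0$ and every unit vector $e'$ close enough to $e$, every small enough arc around $Z$ is, for $t$ near $T$, an $\eta$-zigzag with axis $e'$ and $m(Z)$ tips. Moreover, $0<\sum_Zm(Z)<\infty$.
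\end{enumerate}
\end{thm}

If $Z=S^1$, the arc in (b) is understood to be $S^1$. In \S\ref{sec:tips} we deduce that every tip is close to a Grim Reaper at all late times.

\subsection*{Instability}
\begin{thm}\label{thm:multi}
For $n\geq2$, the initial curves that develop a Type~II singularity with $m(Z)\geq2$ for some cluster form a meagre subset of $\I_n$.
\end{thm}

\begin{thm}\label{thm:single}
For $n\geq3$, the initial curves that develop a Type~II singularity with $m(Z)\leq1$ for all clusters form a meagre subset of $\I_n$.
\end{thm}

\begin{thm}\label{thm:closed}
For $n\geq2$, the initial curves outside $\mathcal R_n$ that develop a Type~I singularity form a meagre subset of $\I_n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\gamma_0\in\mathcal R_n$, then at some time $t<T$ the curve projects onto an embedded plane curve of positive curvature. Nearby flows do the same, so $\mathcal R_n$ is open by Theorem \ref{thm:sun}. Its complement is meagre by Theorems \ref{thm:structure}--\ref{thm:closed}, so it is dense.
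\end{proof}

For $n=2$ the same theorems show that a generic immersed plane curve either shrinks to a round point or has exactly one tip in each singular cluster.

Theorem \ref{thm:closed} follows a known pattern; compare \cite{CM19,SX} for hypersurfaces. The main difficulty is Type~II, where we have no bound on the blow-up rate. Our tool is a weighted estimate for the adjoint of the linearized flow (Proposition \ref{prop:main}), which holds regardless of that rate. It shows that variations of the initial curve can delay the tips independently, and that they can move the two sheets at an isolated tip apart in any normal direction.

The first property prevents two tips from arriving at a point together. For the second, attach to an isolated tip the vector $w\in e^\perp$ that points from one of its sheets to the other. A singularity requires $w=0$. These are $n-1$ conditions along a one-parameter motion, and a covering argument shows that they are generically avoided when $n\geq3$.

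Two complications affect the proofs. Hairs, that is, doubled arcs of $\gamma_T$, have been excluded only for plane curves \cite{ASS}, so we must allow a tip to travel a definite distance in arbitrarily short time. Also, a path of initial curves may contain flows that become singular earlier than their neighbors. We pass these by using extra dimensions as a regularization, through Theorem \ref{thm:sun} and the ramps of Altschuler and Grayson \cite{AG}.

\subsection{Outline of the paper}
\S\ref{sec:known} collects preliminaries. Theorem \ref{thm:structure} is proved in \S\ref{sec:structure} and \S\ref{sec:tips}. The weighted estimate is in \S\ref{sec:estimate}. Theorems \ref{thm:multi}, \ref{thm:single} and \ref{thm:closed} are proved in \S\ref{sec:multi}, \S\ref{sec:single} and \S\ref{sec:closed}.

\section{Known results and preliminaries}\label{sec:known}
\subsection{Known results}
Besides Theorem \ref{thm:sun}, Huisken's monotonicity formula \cite{Hu} and linear parabolic theory, we use the following facts.
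\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} \cite{Alt,AG} The curvature is unbounded as $t\to T$, and local curvature bounds give local bounds on all derivatives. Before time $T$ the flow depends smoothly on $\gamma_0$. One has $\partial_t\,ds=-k^2ds$ and, weakly, $k_t\leq k_{ss}+k^3$. Hence $\K(S^1,t)$ is nonincreasing.
\item\label{K2} \cite{An88} Consider a nonzero solution of a smooth scalar linear parabolic equation on $S^1$, or on an interval at whose ends it does not vanish. Its number of zeros is finite for positive times, is nonincreasing, and drops at every multiple zero. We apply this to $x_v=\langle\gamma,v\rangle$ and $|\gamma-p|^2+2t+\mathrm{const}$, which solve $f_t=f_{ss}$, and to $\partial_ux_v$.
\item\label{K3} \cite{Mi} The total curvature of an arc is $\pi$ times the average over unit vectors $v$ of the number of critical points of $x_v$.
\item\label{K4} \cite{AL,AAAW} A complete solution of the shrinker equation $\kappa+\gamma^\perp=0$ is planar. It is a line through the origin or has positive periodic curvature. Up to rotation, only finitely many closed shrinkers, including multiple covers, have total curvature below a given bound. Only the simple circle has turning number one.
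\item\label{K5} \cite{BLT} The only convex ancient solutions of planar CSF are lines, shrinking circles, Angenent ovals and Grim Reapers.
\end{enumerate}

By \ref{K1}, $T$ is lower semicontinuous and $L_T$ is upper semicontinuous on $\I_n$. We call $\gamma_0$ a \emph{continuity point} if both are continuous at $\gamma_0$. The continuity points form a residual set.

We also need two integrations by parts. The first variation formula for the field $\gamma/\max\{|\gamma|,\varrho\}$ shows that the length in a ball of radius $\varrho$ is at most $\K_0\varrho$. If $y$ is the displacement of $\gamma$ from a fixed line, then on any arc $I$,
\begin{equation}\label{eq:tube}
\int_I|y_s|^2\,ds\leq(\K(I,t)+2)\sup_I|y|.
\end{equation}

\subsection{Flows that lose little length}
\begin{lem}\label{lem:loss}
Suppose that $0\leq t_2-t_1\leq\mu^2$ and $L(t_1)-L(t_2)\leq\mu$.
\begin{enumerate}[label=(\alph*)]
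\item For all $u$, one has $|\gamma(u,t_2)-\gamma(u,t_1)|\leq(3+\K_0)\mu$.
\item Let $\varrho\geq\mu$. Let $I$ be an arc whose complement has length greater than $4\varrho$ at time $t_1$, and let $I^+$ be its $2\varrho$-neighborhood at that time. Then $\K(I,t_2)\leq\K(I^+,t_1)+C\K_0\mu^2/\varrho^2$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) If $L(t_2)<\mu$, use that the flow stays in the convex hull of $\gamma(\cdot,t_1)$. Otherwise take an arc containing $u$ of length $\mu$ at time $t_2$. Its length at time $t_1$ is at most $2\mu$. The mean of $\gamma(\cdot,t)$ over this arc, with respect to the fixed measure $ds_{t_2}\leq ds_t$, moves with speed at most $\K_0/\mu$.

(b) Let $\psi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\varphi=\psi\big((\operatorname{dist}_t(u,I)+L(t_1)-L(t))/\varrho\big).
\]
The argument of $\psi$ is nondecreasing in $t$. So by \ref{K1}, $\frac d{dt}\int\varphi k\,ds\leq\int\varphi_{ss}k\,ds\leq C\K_0/\varrho^2$.
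\end{proof}

Part (a) gives the uniform limit $\gamma_T$, whose existence is known \cite{Ha,Su24}.

\subsection{Jacobi fields and their adjoints}
The normal part $V$ of a variation through flows is a \emph{Jacobi field}:
\[
\nabla_tV=\nabla_s^2V+\langle V,\kappa\rangle\kappa,
\]
where $\nabla$ is the normal connection. Examples are $\kappa$ and $v^\perp$ for a constant vector $v$. An \emph{adjoint field} is a normal field, solved for backward in time, with
\[
-\nabla_t\xi=\nabla_s^2\xi+\langle\xi,\kappa\rangle\kappa-k^2\xi.
\]
Direct computation gives
\begin{gather}
(\partial_t+\partial_s^2)|\xi|^2=2|\nabla_s\xi|^2+2k^2|\xi|^2-2\langle\xi,\kappa\rangle^2\geq0,\label{eq:sub}\\
\frac d{dt}\int\chi\langle\xi,V\rangle\,ds=\int\Big[(\chi_t-\chi_{ss})\langle\xi,V\rangle-2\chi_s\langle\xi,\nabla_sV\rangle\Big]ds\label{eq:flux}
\end{gather}
for any smooth function $\chi$. Thus the pairing $(\xi,V)=\int\langle\xi,V\rangle ds$ is constant, and $\sup|\xi|$ does not increase backward in time. By duality,
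\begin{equation}\label{eq:L1}
\int|V|\,ds\quad\text{is nonincreasing.}
\end{equation}
This is an infinitesimal form of the known estimate for the area spanned by two flows; see \cite{AG,MT}.

\begin{lem}\label{lem:dense}
For $t_1<T$, the values at time $t_1$ of Jacobi fields defined on $[0,T)$ are $C^\infty$-dense among normal fields. The same holds for solutions of $f_t=f_{ss}$ among functions.
\end{lem}
\begin{proof}
A distribution annihilating these values is the final value of an adjoint solution that vanishes at time $0$. It is zero by backward uniqueness for linear parabolic systems.
\end{proof}

\section{The structure of singularities}\label{sec:structure}
In this section $\gamma$ is an arbitrary closed CSF. We fix a point of $\gamma_T(S^1)$, take it as the origin, and set $\Gamma=\gamma/r$ and $\tau=-\frac12\log(T-t)$.

\subsection{Closed shrinkers or lines}\label{sub:alt}
By the minimum principle for $|\gamma|^2-r^2$, the curve $\Gamma$ always meets the closed unit ball. Huisken's quantity $\int_\Gamma e^{-|\Gamma|^2/2}$ decreases in $\tau$ at the rate $\int_\Gamma|\kappa_\Gamma+\Gamma^\perp|^2e^{-|\Gamma|^2/2}$. Hence this rate tends to zero along some times $t_i\uparrow T$ for which $r_i=r(t_i)$ satisfies $r_{i+1}/r_i\to1$. The curves $\Gamma_i=\gamma(\cdot,t_i)/r_i$ have locally bounded length and $\int k^2$. So their arc-length parameterizations, based at points in a bounded set, subconverge in $C^1_{loc}$ to shrinkers. This is White's argument, recalled in \cite[\S2]{Su25}.

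Suppose that the lengths of the $\Gamma_i$ do not tend to infinity. Their finite limit points lie in a finite set by \ref{K4}, and from one index to the next they grow at most by the factor $r_i/r_{i+1}$. So they are bounded, and so is $\int_{\Gamma_i}k^2$. By interpolation,
\[
\frac d{dt}\int k^2ds=\int\big(k^4-2|\nabla_s\kappa|^2\big)ds\leq C\Big(\int k^2ds\Big)^3.
\]
Thus $\int_\Gamma k^2$ is bounded at all times. A smooth blow-up at a scale much smaller than $r$ would then be flat, so $kr$ is bounded. The monotonicity formula now gives Theorem \ref{thm:structure}(a).

From now on suppose that the lengths tend to infinity for every choice of origin in $\gamma_T(S^1)$. We then say that $\gamma$ is of \emph{line type}. The limits have finite total curvature, so they are lines by \ref{K4}. Thus, for fixed $\Lambda$ and large $i$, each component of $\Gamma_i\cap B_\Lambda$ is $C^1$-close to a diameter.

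\subsection{Each cluster follows a single line}
The length bound in balls shows that $\gamma_T^{-1}(0)$ has finitely many components. Let $Z$ be one of them. Choose a closed arc $I$ containing $Z$ in its interior, with $\gamma_T\neq0$ on $I\setminus Z$. If $Z=S^1$, take $I=S^1$.

By \ref{K2}, at late times $I\cap\{|\gamma|<r\}$ consists of a constant number $M$ of continuously moving arcs, which we call \emph{chords}. The minimum principle gives $M\geq1$. The complementary arcs are \emph{loops}, which lie between two chords, and two \emph{tails} if $Z\neq S^1$. Each loop shrinks to the origin.

\begin{lem}\label{lem:oneline}
There are unit vectors $e_i$ with $e_{i+1}-e_i\to0$ such that the following hold for each $\Lambda\geq100$ and all large $i$.
\begin{enumerate}[label=(\alph*)]
\item $\Gamma_i(I)\cap B_{4\Lambda}$ consists of $M$ arcs, each $o(1)$-close in $C^1$ to the diameter in the direction $e_i$.
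\item For all $t\geq t_i$, the part of $\gamma(I,t)$ in $A_i=\{\Lambda r_i\leq|q|\leq2\Lambda r_i\}$ lies within $2r_i$ of $\R e_i$. If $Z\neq S^1$, the part of one fixed tail in $A_i$ lies within $2r_i$ of $\R_+e_i$.
\end{enumerate}
\end{lem}
\begin{proof}
At time $t_i$, inside $B_{4\Lambda r_i}$, a tail is close to one ray and a loop is close to two rays. Suppose that the loop or tail later passes through $q\in A_i$. Apply the minimum principle on it to $|\gamma-q|^2-r^2$, which is positive at its endpoints. We find that at time $t_i$ it had a point within $r_i$ of $q$. So in $A_i$ it stays within $2r_i$ of its rays.

On a loop, the function $|\gamma|^2-r^2-\Lambda^2r_i^2$ has two zeros at time $t_i$. By \ref{K2} it is positive on a single arc with continuously moving endpoints, until this arc disappears. At the first time when $\max|\gamma|=2\Lambda r_i$ on the loop, the arc lies in $A_i$. Hence the $2r_i$-neighborhoods of the two rays meet in $A_i$, and the angle between the rays is at most $C/\Lambda$.

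Since $\Lambda$ is arbitrary, this angle tends to zero. So consecutive chords, and hence all chords, approach a common line. Let $e_i$ be the direction of the ray of one fixed tail, or of one fixed loop if $Z=S^1$. Applying the first paragraph at time $t_{i+1}$ gives $e_{i+1}-e_i\to0$.
\end{proof}

\subsection{Uniqueness of the line}
We will use the following consequence of \ref{K2}. If $x_v$ is nonconstant, then at late times its critical points are nondegenerate and move continuously. Its local maximum values strictly decrease, and its local minimum values strictly increase.

\begin{lem}\label{lem:unique}
The sequence $e_i$ converges.
\end{lem}
\begin{proof}
Let $Z\neq S^1$, and suppose that $e\neq e'$ are limit points. For $v=e-e'$, Lemma \ref{lem:oneline}(b) with large $\Lambda$ shows that the number of sign changes of $x_v$ on the tail is unbounded as $t\to T$. This contradicts \ref{K2}.

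Now let $Z=S^1$, and let $E$ be the span of the limit points. Since $e_{i+1}-e_i\to0$, it suffices to rule out $\dim E\geq2$.

\emph{Step 1: a locally convex projection.} Each unit vector $v\in E$ has $\langle v,e\rangle\neq0$ for some limit point $e$. Take $\Lambda$ large, and then $i$ large with $e_i$ near $e$. After time $t_i$ the zeros of $x_v$ move continuously, cannot enter $A_i$, and converge to the origin. So at time $t_i$ they all lie in $B_{\Lambda r_i}$, and there are exactly $M$ of them. All critical values tend to $0$, so local maxima are positive and local minima are negative. Hence $x_v$ also has exactly $M$ critical points.

Having $M$ simple zeros and $M$ nondegenerate critical points is an open condition on $v$. For $v\in E$ it persists in time, since neither count can drop below $M$. By compactness it holds for all unit $v\in E$ after a fixed time. Let $P$ be the projection onto $E$. No nonzero $v\in E$ is orthogonal to both $P\gamma$ and $P\gamma_s$, or to both $P\gamma_s$ and $P\gamma_{ss}$. Thus $\dim E=2$, and $P\gamma$ is a locally convex curve whose polar angle is strictly monotone. Orient $E$ so that this angle increases. Looking at a maximum of $|P\gamma|$, we see that the tangent angle increases too.

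\emph{Step 2: a supersolution.} This step extends the use of the difference of two branches in \cite[\S5]{Su25}. Let $j$ be the first index with $r_j\leq r_i/2$. Take oriented coordinates $(x,y)$ on $E$ with the $x$-axis along $Pe_i$. By Lemma \ref{lem:oneline}, for large $i$ all critical values of $x$ have modulus greater than $10r_i$ at time $t_j$, and hence on $[t_i,t_j]$. So over $|x|\leq10r_i$ the curve $P\gamma$ consists of $M$ graphs $y_l(x,t)$. They satisfy $\partial_ty_l=x_s^2\,\partial_x^2y_l$.

Put $Y=\sum\pm y_l$, with the sign $+$ where $x_s<0$. Each term is concave and is positive at $x=0$. Since $x_s^2\leq1$, it follows that $Y_t\geq Y_{xx}$. Also $Y\geq0$, because $Y$ is the integral along a vertical line of the winding number of $P\gamma$, which is nonnegative. Concavity at time $t_i$ and the comparison principle give
\[
Y(x,t)\geq Y(0,t_i)\Big(1-\frac{\sqrt{x^2+2(t-t_i)}}{10r_i}\Big),\qquad\text{so}\quad Y(0,t_j)\geq0.9\,Y(0,t_i).
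\]

Let $S_i>0$ be the sum of the distances from the origin to the projected chords at time $t_i$. The chords have slope $o(1)$ at both times, so $Y(0,t_i)/S_i\to1$ and $Y(0,t_j)/S_j\to1$. Hence $S_j/r_j\geq1.6\,S_i/r_i$ for all large $i$. This contradicts $S_i/r_i\to0$.
\end{proof}

\subsection{Zigzags}\label{sub:zigzag}
Let $e=\lim e_i$. By Lemma \ref{lem:oneline}(b), for each $\epsilon>0$,
\begin{equation}\label{eq:cone}
\operatorname{dist}(\gamma,\R e)\leq\epsilon|\gamma|+C_\epsilon r(t)
\end{equation}
on a small enough arc around $Z$ at late times. Set $m(Z)=M$ if $Z=S^1$, and $m(Z)=M-1$ otherwise.

Let $\langle v,e\rangle\neq0$, and let $I'$ be a small arc around $Z$, depending on $v$. By \eqref{eq:cone}, $x_v$ stays away from zero at the ends of $I'$. It has $M$ zeros in $I'$ at the times $t_i$, and hence at all late times. If $I'$ is small, it contains only critical points whose values tend to $0$. Among these the maxima are positive and the minima are negative. So there is exactly one between any two consecutive zeros, and there are no others. Thus $x_v$ has $m(Z)$ critical points in $I'$, which is (i) of Definition \ref{def:zigzag}.

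These critical points converge to the origin, and their values alternate in sign. By Lemma \ref{lem:oneline}(a) and the monotonicity of critical values,
\begin{equation}\label{eq:far}
|x_v|/r(t)\to\infty\quad\text{at each of them.}
\end{equation}

The number of critical points of $x_v$ is bounded by its initial value, which is integrable in $v$. So \ref{K3}, Fatou's lemma and dominated convergence give
\[
\lim_{I'\downarrow Z}\ \limsup_{t\to T}\K(I',t)\leq m(Z)\pi,
\]
which is (ii).

Finally, take $v=e'$. A sheet of extent $D$ contains a zero of $x_v$, and $D/r\to\infty$. By \eqref{eq:cone} it lies within $C(\epsilon+|e-e'|)D$ of $\R e'$. Since $1-|x_s|\leq|y_s|^2$, (iii) follows from \eqref{eq:tube}.

This proves the zigzag property in Theorem \ref{thm:structure}(b) for flows of line type. The remaining assertions of (b) are contained in Proposition \ref{prop:atlas}.

\section{Grim Reapers at the tips}\label{sec:tips}
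The results of this section apply to any flow made of zigzags, whether or not it becomes singular.

\subsection{Atlases}
\begin{defi}
A \emph{chart} consists of a closed arc $I\subset S^1$ or $I=S^1$, an affine function $x=\langle\cdot,e\rangle-x_0$ with $|e|=1$, an integer $m_I\geq0$, and a radius $\rho_I>0$. An \emph{atlas} is a finite set of charts in which the arcs with $m_I>0$ are disjoint. A closed curve \emph{$\eta$-fits} the atlas if:
\begin{itemize}
\item on each $I$ it is an $\eta$-zigzag with axis $e$ and $m_I$ tips;
\item $|x|\leq\rho_I/4$ at the tips, and $\rho_I\leq|x|\leq2\rho_I$ at the ends of $I$;
\item the sets $\{u\in I:|x|\leq\rho_I/2\}$ cover $S^1$.
\end{itemize}
\end{defi}

Number all tips by $j=1,\dots,m$. In a chart, $y$ denotes the component of $\gamma$ orthogonal to $e$, and the \emph{slope} of a sheet is $|y_x|$. Let $X_j$ be the value of $x$ at tip $j$. Put $\sigma_j=1$ at a maximum and $\sigma_j=-1$ at a minimum. The \emph{width} of the tip is $h_j=1/|x_{ss}|$. Along the flow,
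\begin{equation}\label{eq:speed}
\sigma_jX_j'=-1/h_j.
\end{equation}
So backward in time the tips recede and the sheets become longer. The \emph{$\Lambda$-core} of tip $j$ is the arc of length $2\Lambda h_j$ centered at it.

\subsection{Curvature estimates}
\begin{lem}\label{lem:tips}
For each small $\epsilon>0$ there is $\eta=\eta(\epsilon,m,n)>0$ with the following property. Let $\rho$ be at most every $\rho_I$, and let a flow $\eta$-fit the atlas on $[t-\rho^2,t]$. Then at time $t$:
\begin{enumerate}[label=(\alph*)]
\item Consider a point with $|x|\leq3\rho_I/4$ whose distance in $x$ from the tips of its sheet is at least $D$, where $D\leq\rho$. There $|\nabla_s^l\kappa|\leq C_lD^{-l-1}$, with $C_l=C_l(m,n)$.
\item Suppose that $h_j\leq\eta\rho$, and rescale so that $h_j=1$. On the $\epsilon^{-1}$-core, and for the preceding time $\epsilon^{-1}$, the flow is $\epsilon$-close in $C^{\lfloor1/\epsilon\rfloor}$ to a Grim Reaper with velocity $-\sigma_je$. Both adjacent sheets have extent at least $\epsilon^{-2}$, and $|\partial_th_j^2|\leq\epsilon$.
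\item If (b) applies to all tips of a chart, then outside their $\epsilon^{-1}$-cores the chart has total curvature and slope at most $\epsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
We argue by compactness, along a sequence with $\eta\to0$.

\emph{Step 1: blow-up limits.} By (iii), the first and the last $\sqrt\eta$-fraction of each sheet contain points where $|x_s|\geq1-\sqrt\eta$. Choose such points, and call the arc between the two next to a tip its \emph{turn}. Across a turn the tangent goes from $\pm e+o(1)$ to $\mp e+o(1)$. By (ii), each turn has total curvature $\pi+o(1)$, so its tangent follows a great half-circle monotonically up to $o(1)$. The rest of the chart has total curvature $o(1)$ and tangent $\pm e+o(1)$.

A complete smooth limit of rescaled curves cannot meet two turns. Otherwise a sheet would have bounded length, and its tangent would jump in the limit. So the limit is a line, or a planar convex curve whose tangents lie in a half-circle from $e$ to $-e$. In a flow of such nonflat curves the plane is constant, since the velocity lies in it. A nonflat complete ancient limit with bounded curvature has no flat slice, by the maximum principle. By \ref{K5} it is a Grim Reaper with axis $e$. In particular it contains a tip.

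\emph{Step 2: proof of (a).} Over an interval of radius $D/4$ about the point, the sheet is a graph during $[t-D^2,t]$. If $kD\to\infty$, the usual point-picking in this region gives a limit as in Step 1. This would put a tip in the interior of a sheet. So $kD$ is bounded, and the derivative bounds follow from \ref{K1}.

\emph{Step 3: bounded curvature near a tip.} Assume $\sigma_j=1$. Let $\mu$ be the smaller of $h_j$ and the arc-length from the tip to the nearest point with $|x_s|=1/2$. Rescale so that $\mu=1$, and put the tip at the origin at time $0$. Both adjacent sheets have length at least $\eta^{-1/2}$. Let $\mathcal S(t')$ be their union at time $t'\leq0$. By \eqref{eq:speed}, $x\to-\infty$ at its endpoints, uniformly in $t'$.

Suppose that the curvature of $\mathcal S$ is unbounded on a compact subset of $\R^n\times(-\infty,0]$. Point-picking gives a Grim Reaper of vanishing size, at a bounded position and a bounded time $t'$. It uses up the total curvature of the turn. So on compact sets $\mathcal S(t')$ approaches a line parallel to $e$. The distance $|y|$ to this line is a subsolution of the heat equation. For each large fixed $S$, the maximum principle on $\mathcal S\cap B_S$ gives
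\[
|y|\leq o(1)+2\big(|\gamma|^2+2(t''-t')\big)/S\qquad\text{at times }t''\in[t',0].
\]
Hence $\mathcal S(0)$ approaches the same line. This contradicts \eqref{eq:tube}, because $|y_s|^2\geq3/4$ on a unit arc at the tip.

\emph{Step 4: the limit is ancient.} Take a smooth limit based at the parameter value $u$ that is the tip at time $0$. It is nonflat at time $0$ by the choice of $\mu$. Let $(-\theta,0]$ be the maximal interval on which the base point stays locally bounded and the limit is nonflat. On it $x_{ss}<0$, and the slices bound nested convex regions $\Omega_{t'}$ in a plane, with $\Omega_0\subset\{x\leq0\}$.

Area is swept at rate at most $\pi$, so the convex set $\Omega_{t'}\cap\{x>0\}$ has area at most $\pi|t'|$. If $\theta<\infty$, these sets contain a fixed disc for $t'\leq-\theta/2$, so they are uniformly bounded. The base point lies on their boundaries, with $x$ bounded away from $0$. So the limit extends past $-\theta$ and is not a line there, a contradiction. Thus $\theta=\infty$, and the limit is a Grim Reaper by \ref{K5}.

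In particular $h_j$ is comparable to $\mu$, and (b) follows. Each $\epsilon^{-1}$-core carries total curvature at least $\pi-4e^{-1/\epsilon}-o(1)$, so (c) follows from (ii).
\end{proof}

\subsection{Position and width vector}
Fix $\eta_*$ such that Lemma \ref{lem:tips} holds with a small absolute $\epsilon$, in all dimensions up to $n+2$. Fix an even smooth function $g\geq0$ supported in $[-\frac12,\frac12]$ with $g(0)>0$. At a tip to which (b) applies, define
\[
c_j=\sigma_j\frac{\int g(x_s)\,x\,ds}{\int g(x_s)\,ds},\qquad w_j=\int g(x_s)\,y_s\,ds\in e^\perp.
\]
The integrals are over the component of $\{|x_s|\leq\frac12\}$ containing the tip. We normalize $g$ so that $|w_j|=h_j$ on a Grim Reaper.

These are smooth functionals of the curve. Their $L^2(ds)$-gradients $\nabla c_j$ and $\nabla w_j$ are normal and are supported on that component. By Lemma \ref{lem:tips}(b) and scaling,
\begin{equation}\label{eq:cw}
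0\leq\sigma_jX_j-c_j\leq\frac{h_j}5,\quad\frac{h_j}2\leq|w_j|\leq2h_j,\quad|\nabla c_j|+|\nabla w_j|\leq\frac C{h_j},\quad\partial_tc_j\leq-\frac1{2h_j}.
\end{equation}

\begin{defi}
A flow is \emph{$\eta$-controlled on $[t_1,t_*]$} if, for some $\rho\leq\min\rho_I$, it $\eta$-fits the atlas on $[t_1-\rho^2,t_*]$, and $R=\sqrt{t_*-t_1}$ satisfies
\[
h_j(t_1)\leq\eta R\ \text{ for all }j,\qquad R\leq\eta\rho.
\]
\end{defi}
By continuity in time, $h_j^2\leq(\eta^2+\epsilon)R^2$ on $[t_1,t_*]$ for such a flow, and all of Lemma \ref{lem:tips} applies there.

\subsection{Atlases for singular flows and their neighbors}
Call an atlas \emph{rational} if its data belong to fixed countable dense sets. We regard $\I_n$ and $\I_{n+1}$ as subsets of $\I_{n+2}$.

\begin{prop}\label{prop:atlas}
Let $\gamma$ be of line type. Then $m=\sum_Zm(Z)$ is finite and positive. For each $\eta\in(0,\eta_*]$ there are a rational atlas, whose charts with tips correspond to the clusters with $m(Z)>0$, and a time $t_0<T$, such that the following hold.
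\begin{enumerate}[label=(\alph*)]
\item On $[t_0,T)$ the flow $\eta$-fits the atlas, and $h_j\leq\frac\eta2\sqrt{T-t}$. The extents of the inner sheets tend to $0$, and their ratios to $r(t)$ tend to $\infty$. We write $c_j^T=\lim_{t\to T}c_j$.
\item For each small $\lambda>0$ there is a neighborhood $\U\subset\I_{n+2}$ of $\gamma_0$ as follows. Every flow starting in $\U$ $\eta$-fits the atlas on $[t_0,T-\lambda]$ with strict inequalities. Suppose that it $\eta_*$-fits up to a time $t\in[T-\lambda,T+\lambda]$ at which $c_j\geq c_j^T-\lambda$ for all $j$. Then at time $t$ it satisfies $h_j^2\leq3\lambda$ and, strictly, all conditions of an $\eta$-fit except possibly (iii) on inner sheets.
\item If $\gamma_0$ is a continuity point and $\tilde\gamma_0\to\gamma_0$ in $\I_n$, then the flow of $\tilde\gamma_0$ satisfies $c_j\geq c_j^T-o(1)$ for as long as it $\eta_*$-fits the atlas.
\end{enumerate}
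In particular, the singularity is of Type~II.
\end{prop}
\begin{proof}
Any neighborhood of a cluster with $m(Z)>0$ carries total curvature at least $3$ at late times. So there are finitely many such clusters.

Fix $\eta'\ll\eta$. By \S\ref{sub:zigzag}, each cluster has a rational chart such that $I$ and a larger arc $I^+$ are $\eta'$-zigzags at late times. We can arrange that at time $T$ one has $|x|<\rho_I/8$ on the cluster, $\rho_I<|x|<2\rho_I$ at the ends of $I$, and $|x|>3\rho_I$ at the ends of $I^+$. Compactness of $S^1$ gives an atlas. If $m$ were $0$, Lemma \ref{lem:tips}(a) would bound the curvature.

(a) By \eqref{eq:far} and \eqref{eq:speed}, $\liminf h_j=0$. For small $\eta'$, Lemma \ref{lem:tips}(b) gives $|\partial_th_j^2|\leq\eta^2/4$ whenever $h_j$ is small. So $h_j^2\leq\eta^2(T-t)/4$ at late times. Since $k\geq1/h_j$ at a tip and $\eta$ is arbitrary, the singularity is of Type~II. The statement on extents follows from \eqref{eq:far}.

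(b) The first assertion is smooth dependence. On $[T-\lambda,t]$, Lemma \ref{lem:tips} gives $h_j^2\leq3\lambda$ and $\max k\leq C\sum h_j^{-1}+C/\rho$. Hence
\[
-L'\leq C\max k\leq C\sum|\partial_tc_j|+C/\rho.
\]
So the length lost on this interval tends to zero as $\lambda\to0$ and $\U$ shrinks. By Lemma \ref{lem:loss}, the curve at time $t$ is uniformly close to $\gamma_T$, and $\K(I,t)\leq m_I\pi+\eta'+o(1)$. Also $\sigma_jX_j=c_j^T+o(1)$.

It remains to check (iii) on outer sheets. The length of $I$ decreases, so it is at most $1+\eta'+o(1)$ times the sum of the outer extents. These extents are comparable to each other, so (iii) holds on each outer sheet.

(c) By the choice of $\gamma_0$ and Lemma \ref{lem:loss}(a), the perturbed curve is uniformly close to $\gamma_T$ at all times near $T$, up to its singular time. Its widths are $o(1)$ there. In a chart with one tip, $\sigma_jX_j=\max_I\sigma_jx$, and the claim follows. For adjacent tips $j,j'$ in one chart,
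\[
\sigma_jX_j\geq-\sigma_{j'}X_{j'}\geq-c_{j'}^T-o(1)=c_j^T-o(1).\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{thm:structure}.

\begin{rmk}\label{rmk:control}
Fix $t_1$ close to $T$, and then take $\lambda$ and $\U$ small. By (a), a flow from $\U$ that $\eta$-fits up to a time $t_*\in[T-\lambda,T+\lambda]$ is $\eta$-controlled on $[t_1,t_*]$. The same holds with any larger accuracy in place of $\eta$. By Lemma \ref{lem:tips}, fitting is preserved under smooth limits of such flows. It is an open condition when the inequalities are strict.
\end{rmk}

\section{A weighted estimate for adjoint fields}\label{sec:estimate}
\subsection{Setup}
Fix a large number $A$ and a function $\zeta\in C_c^\infty(0,3A)$ with $|\zeta|\leq A+1$ such that
\[
\zeta(\bar x)=\bar x\ \text{ on }[1,A],\qquad\zeta(\bar x)=\bar x-3A\ \text{ on }[2A,3A-1],\qquad\zeta'\geq0\ \text{ outside }(A,2A).
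\]
For large $A$, Gaussian decay gives two properties.
\begin{enumerate}[label=(Z\arabic*)]
\item\label{Z1} $\int\zeta(\bar x)e^{-\bar x^2/4}d\bar x>0$.
\item\label{Z2} Let $f$ solve the heat equation on $[1,3A]\times[0,2]$, with initial value $\zeta$ and $|f|\leq A+2$. Then $f_{\bar x}\geq1/2$ at $\bar x=A/2$ and at $\bar x=5A/2$. The same holds on shorter time intervals.
\end{enumerate}
Only \ref{Z1} is used in this section.

Let a flow be $\eta$-controlled on $[t_1,t_*]$. We define test fields at time $t_1$. Let $K_j$ equal $\kappa$ between the midpoints of the two sheets adjacent to tip $j$, and $0$ elsewhere. If tip $j$ is alone in its chart, let
\[
\zeta_j=\zeta(\bar x),\qquad\bar x=\sigma_j\big(X_j(t_*)-x\big)/R,
\]
on the sheet that follows the tip, and $\zeta_j=0$ elsewhere.

For $\alpha\in\R^m$ and $\omega$ orthogonal to the axis $e$ of tip $1$, let $\xi$ be the adjoint field with
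\begin{equation}\label{eq:final}
\xi=\sum_j\alpha_jh_j\nabla c_j+h_1\nabla\langle w_1,\omega\rangle\qquad\text{at time }t_*.
\end{equation}
We consider two situations. In each, some tips are \emph{marked}.
\begin{enumerate}[label=(\Alph*)]
\item $\beta=1/2$ and $\omega=0$. The marked tips are those in charts with at least two tips. A number $h\leq R$ is given such that, at time $t_*$, inner sheets have extent at least $h$ and marked tips have width at most $\eta h$. We set
\[
Q=\sum_j|(\xi(t_1),K_j)|.
\]
\item $1<\beta<2$, and there are no inner sheets. Only tip $1$ is marked, and $h=h_1(t_*)$. We set
\[
Q=\sum_j|(\xi(t_1),K_j)|+R^{-1}\max_{v\perp e,\ |v|=1}|(\xi(t_1),\zeta_1v^\perp)|.
\]
\end{enumerate}
Put $d_j=h$ for marked tips and $d_j=R$ for the others.

\begin{prop}\label{prop:main}
There are $\eta>0$ and $C$, depending only on $\beta$, $m$ and the ambient dimension, such that in both situations
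\[
\sup|\xi(\cdot,t_1)|+\sum_j(d_j/R)^\beta|\alpha_j|+(h/R)^\beta|\omega|\leq CQ.
\]
\end{prop}

Because of the first term on the left, the estimate remains true, with $2C$, if the test fields in $Q$ are replaced by fields close enough to them in $L^1$.

\subsection{Proof of Proposition \ref{prop:main}}
We use a blow-up argument in the manner of \cite{Si}. On a chart with marked tips define
\[
d(u,t)=\min\Big\{R,\ \min_j\big(h^2+t_*-t+|x-X_j(t_*)|^2\big)^{1/2}\Big\},
\]
where $j$ runs over the tips of that chart. Elsewhere put $d=R$. Then $d=R$ at time $t_1$, and always $d^2\geq t_*-t$.

If the proposition fails, there is a sequence with $\eta\to0$, $Q\to0$ and
\begin{equation}\label{eq:norm}
\sup_{S^1\times[t_1,t_*]}(d/R)^\beta|\xi|+\sum_j(d_j/R)^\beta|\alpha_j|+(h/R)^\beta|\omega|=1.
\end{equation}
We suppress the index and pass to subsequences freely. By Lemma \ref{lem:tips}(b),
\begin{equation}\label{eq:slow}
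h_j=o(R),\qquad\partial_th_j^2=o(1).
\end{equation}

To \emph{normalize at} a point $(u,t)$ means to rescale parabolically so that $d(u,t)=1$ and $t_*=0$, and to multiply $\xi,\alpha,\omega$ by the new value of $R^{-\beta}$. Then
\[
R\geq1,\qquad t\in[-1,0],\qquad|\xi|\leq d^{-\beta},\qquad Q\to0.
\]
We will show that every term of \eqref{eq:norm} tends to zero.

\emph{Step 1: the smallest scale in situation (B).} Normalize at tip $1$ at time $t_*$, so that $h=1$ and $R\to\infty$. The flow converges to a Grim Reaper for $t\leq0$, whose tip we place at $|x|=|t|$. The fields converge to an adjoint field with $|\xi|\leq(1+|t|+x^2)^{-\beta/2}$.

Translations along the axis, rotations about it and parabolic dilations give Jacobi fields $V$ with
\[
|V|+|\nabla_sV|\leq C+C|t|k.
\]
They realize every value of $(Dc_1(V),Dw_1(V))$ at time $0$. The pairing $(\xi,V)$ is constant, by \eqref{eq:flux} and the decay of $\xi$ at spatial infinity. Since $k$ decays exponentially away from the tip,
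\[
|(\xi,V)|\leq C|t|^{(1-\beta)/2}+C|t|^{1-\beta}\to0\qquad\text{as }t\to-\infty.
\]
At time $0$ the pairing equals $\alpha_1Dc_1(V)+\langle\omega,Dw_1(V)\rangle$. So in the limit $\alpha_1=0$ and $\omega=0$, and then $\xi=0$ by the maximum principle. Hence $(d/R)^\beta|\xi|\to0$ wherever $d=O(h)$. In situation (B) we need from now on only consider points with $d/h\to\infty$.

\emph{Step 2: the pairing with $\kappa$ at a tip.} Normalize at tip $j$ at a time $t$. By \eqref{eq:slow} and the hypotheses, all widths in its chart tend to zero on bounded time intervals.

At time $t$ the two adjacent sheets have extent at least some fixed $c\in(0,1)$. This is clear for outer sheets. An inner sheet has extent at least $h+|X_j(t)-X_j(0)|$. By \eqref{eq:speed} and \eqref{eq:slow}, $|X_j(t)-X_j(0)|\geq|t|/\sqrt{h^2+|t|}$. Since $d=1$ at the tip, the claim follows.

On these two sheets let $\chi$ be a fixed smooth function of $x$. We take $\chi=1$ where $\sigma_j(X_j(t)-x)\leq c/4$, and $\chi=0$ where $\sigma_j(X_j(t)-x)\geq c/2$. Extend $\chi$ by zero, and put
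\[
B(t')=\int\chi\langle\xi,\kappa\rangle\,ds\qquad\text{at times }t'\leq t.
\]
At these times the transition region of $\chi$ has $d\geq1/2$ and is at distance at least $c/4$ from the tips of its sheets. So $\xi$ is bounded there. By Lemma \ref{lem:tips}(a),(c) and interpolation, $\kappa$ and $\nabla_s\kappa$ tend to zero there on bounded time intervals. Since $x_t=x_{ss}$, the function $\chi_t-\chi_{ss}$ is bounded. By \eqref{eq:flux}, $B$ changes by $o(1)$ on bounded time intervals.

If $R$ is bounded, then $B(t_1)=(\xi(t_1),K_j)+o(1)\to0$ by Lemma \ref{lem:tips}(c). If $R\to\infty$, then $|B(t-S^2)|\leq CS^{-\beta}$ for each fixed $S$. In both cases $B(t)\to0$.

\emph{Step 3: the cores.} Continue at the same tip, and rescale space and time further so that $h_j(t)=1$, without changing the values of $\xi$. Shift $t$ to $0$. The flow converges to a Grim Reaper on a forward interval of length $\theta\in[0,\infty]$, which ends at the limit of $t_*$. The limit field satisfies $|\xi|\leq1$. By Step 2, Lemma \ref{lem:tips}(c) and \eqref{eq:flux}, it satisfies $(\xi,\kappa)=0$ at all times.

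If $\theta<\infty$, the final value is $\alpha_j\nabla c_j$. The term with $\omega$ does not occur, since that would be the case of Step 1. As $(\nabla c_j,\kappa)=-1$, we get $\alpha_j=0$ and then $\xi=0$.

Let $\theta=\infty$. On the Grim Reaper, $\partial_t(k\,ds)=k_{ss}\,ds$. The measure $k\,ds=\operatorname{sech}s\,ds$ is comparable to $e^{-|s|}ds$, so it satisfies a Poincar\'e inequality. The component of $\xi$ along $\kappa/k$ has mean zero for this measure. The other components are penalized by the zeroth-order terms of \eqref{eq:sub}. Hence
\[
\frac d{dt}\int|\xi|^2k\,ds=2\int\big(|\nabla_s\xi|^2+k^2|\xi|^2-\langle\xi,\kappa\rangle^2\big)k\,ds\geq c\int|\xi|^2k\,ds.
\]
Since $\xi$ is bounded for all positive times, $\xi=0$.

We have now shown that the terms with $\alpha$ and $\omega$ in \eqref{eq:norm} tend to zero. By a diagonal argument there is also $\Lambda\to\infty$, as slowly as we like, such that
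\begin{equation}\label{eq:cores}
(d/R)^\beta|\xi|\to0\quad\text{uniformly on all $\Lambda$-cores at all times.}
\end{equation}
So there are points $(u,t)$ outside the cores at which $(d/R)^\beta|\xi|\geq1/2$. Normalize at such a point.

\emph{Step 4: vanishing at the end of a sheet's life.} If the point lies in the part $|x|\leq\rho_I/2$ of a chart with marked tips, work in that chart. Otherwise work in any chart in which $|x|\leq\rho_I/2$ at the point. In the latter case $d=R$ on the sheet at bounded distance from the point, since $R=o(\rho)$.

The widths in the chart tend to zero on bounded time intervals, so the speeds of the tips tend to infinity. Hence there is a limiting time $t^\dagger\in[\lim t,0]$ with the following property. Before $t^\dagger$, the sheet through our point converges smoothly to a static line parallel to $e$. At times in $(t^\dagger,0]$, its $x$-range leaves every bounded interval about the point.

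Let $x_0$ be such that the limiting weight is positive at $(x_0,t^\dagger)$. Choose $a>0$ and $H$ with $|\xi|^2\leq H$ on the part of the sheet where $|x-x_0|\leq a$, up to times near $t^\dagger$. Let $W$ be this part with the $\Lambda$-cores removed. At some time $t^\sharp=t^\dagger+o(1)$, either $W$ becomes empty, or $t^\sharp=0$ and $\xi=0$ on $W$. Let $\bar k(t')$ be the maximum of $k$ on $W$ at time $t'$. By Lemma \ref{lem:tips}(a) and \eqref{eq:speed},
\[
\bar k\leq C+\frac C\Lambda\sum_j|X_j'|\,\mathbf 1_{\{|X_j-x_0|\leq a+1\}},\qquad\text{so}\quad\int_{t'}^{t^\sharp}\bar k\leq C(t^\sharp-t')+o(1).
\]
The function
\[
\varphi=\frac H{a^2}\Big((x-x_0)^2+\int_{t'}^{t^\sharp}(2+4a\bar k)\Big)
\]
satisfies $(\partial_{t'}+\partial_s^2)\varphi\leq0$ on $W$. By \eqref{eq:sub}, \eqref{eq:cores} and the maximum principle, $|\xi|^2\leq\varphi+o(1)$ on $W$. Thus
\begin{equation}\label{eq:wake}
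|\xi|^2(x_0,t')\leq C(t^\dagger-t')+o(1),
\end{equation}
locally uniformly in $x_0$. At our chosen point this forces $\lim t<t^\dagger$.

\emph{Step 5: the limit on the line.} We obtain a nonzero $e^\perp$-valued solution of $\xi_t+\xi_{xx}=0$ on the line for $t<t^\dagger$, bounded by the limit of $d^{-\beta}$. By \eqref{eq:wake} it tends to zero as $t\to t^\dagger$, except at the finitely many points where the limiting weight vanishes. If there are no such points, then $\xi=0$. In situation (A), $|x|^{-\beta}$ is locally integrable, so $\xi\to0$ in $L^1_{loc}$ and again $\xi=0$.

There remains situation (B) with $t^\dagger=0$ and one exceptional point, which we take to be $x=0$. Extend $\xi$ by zero to $t>0$. It is locally integrable, and $\xi_t+\xi_{xx}$ is supported at the origin. So $\xi$ is a finite combination of $x$-derivatives of the backward heat kernel $G$. Since $|\xi|\leq(x^2+|t|)^{-\beta/2}$ near the origin and $\beta<2$, we get $\xi=qG$ with $q\in e^\perp$. In the same way, the limit on the other sheet of tip $1$ is $q'G$.

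If $R\to\infty$, the bound $|\xi|\leq|t|^{-\beta/2}$ with $\beta>1$ gives $q=0$.

Suppose that $R$ is bounded. Before passing to the limit, apply \eqref{eq:flux} on the chart with $V=v^\perp$, where $v\perp e$, and with a compactly supported $\chi(x)$ equal to $1$ near $x=0$. Translation by $v$ does not change $c_1$ or $w_1$, so $\int\chi\langle\xi,v\rangle ds=0$ at time $0$. The right side of \eqref{eq:flux} is bounded, because $\xi$ is bounded on the transition region and $|\nabla_sV|\leq k|v|$. So $|\int\chi\langle\xi,v\rangle ds|\leq C|t|$. Passing to the limit and letting $t\to0$ gives $q+q'=0$. Finally, $Q\to0$ and \ref{Z1} show that one of $q,q'$ vanishes. So both do.

In every case $\xi=0$, which is a contradiction. \qed

\section{Clusters with several tips}\label{sec:multi}
In this section we prove Theorem \ref{thm:multi}. If two tips met for a locally dense set of initial curves, their meeting place would be a bounded function of the initial curve whose gradient is everywhere arbitrarily large.

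\subsection{Setup}
Fix $m$. Let $\eta\leq\eta_*$ be given by Proposition \ref{prop:main}(A) in $\R^{n+2}$, and fix $\epsilon\ll\eta$. Let $\mathcal M$ be the set of continuity points whose flows have a Type~II singularity with $m$ tips in all and with some $m(Z)\geq2$. It suffices to show that $\mathcal M$ is meagre.

For each member of $\mathcal M$, choose an atlas as in Proposition \ref{prop:atlas} with accuracy less than $\eta/2$, and a rational time $t_0$. By Lemma \ref{lem:tips}(c), we can take the accuracy so small and $t_0$ so late that on $[t_0,T)$ every inner sheet, with tips $j,j'$, satisfies
\begin{equation}\label{eq:uniform}
\begin{gathered}
c_j+c_{j'}\geq2m\sqrt{T-t},\\
|y_x|\leq\epsilon\ \text{ at distance at least $\epsilon\sqrt{T-t}$ in $x$ from its tips.}
\end{gathered}
\end{equation}
There are countably many choices. So if $\mathcal M$ is not meagre, one atlas and one $t_0$ serve a set $\mathcal Y\subset\mathcal M$ that is dense in a nonempty open set. Fix $\gamma_0\in\mathcal Y$ in that open set.

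Choose $t_1$ as in Remark \ref{rmk:control}. By Lemma \ref{lem:dense}, choose $\phi_1,\dots,\phi_m\in C^\infty(S^1,\R^n)$ whose Jacobi fields at time $t_1$ are $L^1$-close to $K_1,\dots,K_m$. For $a\in\R^m$ and $b>0$, let $\gamma^{a,b}$ be the flow starting at
\[
\Big(\gamma_0+\sum a_j\phi_j,\ b\cos u,\ b\sin u\Big)\in\I_{n+2}.
\]
This is the wave approximation of \cite{Ha}. By Theorem \ref{thm:sun}, it is smooth until it shrinks to a point.

Take $\lambda$ small and $\U$ convex as in Proposition \ref{prop:atlas}(b). The \emph{gaps} of a curve are the numbers $c_j+c_{j'}$, one for each inner sheet, and the numbers $c_j-c_j^T+\lambda$, one for each tip. Put
\[
\ell=\Big(\sum\mathrm{gap}^{-1}\Big)^{-1}.
\]
While the gaps are positive, $\ell$ is a smooth function of $(c_1,\dots,c_m)$ with positive partial derivatives, so it decreases in time.

Shrink $\U$ so that $\mathcal Y$ is dense in $\U\cap\I_n$, and so that all flows from $\U$ strictly $\eta$-fit up to the time $t_2=T-\lambda^3/2$, with $\ell(t_2)\geq\ell_0>0$. By Proposition \ref{prop:atlas}(c), we may also assume that each flow from $\mathcal Y\cap\U$ has singular time $\tilde T\leq T+\lambda^3$ and satisfies $c_j\geq c_j^T-\lambda/2$. Together with \eqref{eq:uniform}, this gives for those flows
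\begin{equation}\label{eq:ell}
\tilde T-t\leq\ell^2\ \text{ on }[T-\lambda^3,\tilde T),\qquad\ell\to0\ \text{ as }t\to\tilde T.
\end{equation}
Fix $a_0>0$ such that the initial curves with $|a|\leq a_0$ and $0\leq b\leq a_0$ lie in $\U$, and such that the fields $(\partial_{a_j}\gamma^{a,b})^\perp$ can serve as test fields in Proposition \ref{prop:main}.

\subsection{The regularized flows fit the atlas}
\begin{lem}\label{lem:fit}
Let $0<h<\ell_0$. If $b>0$ is small enough, then for all $|a|\leq a_0$ the flow $\gamma^{a,b}$ $\eta$-fits the atlas up to a time $t_h(a)\in(t_2,T+\lambda)$ at which $\ell=h$. At that time the tips of inner sheets have width at most $\eta h$.
\end{lem}
\begin{proof}
Choose $\tilde\gamma_0\in\mathcal Y\cap\U$ within $b$ of $\gamma_0+\sum a_j\phi_j$ in $C^0$. Join it by a segment, parameterized by $\theta\in[0,1]$, to the initial curve of $\gamma^{a,b}$. Call $\theta$ \emph{good} if its flow $\eta$-fits up to a time, at most $T+\lambda$, at which $\ell=h$. By \eqref{eq:ell}, $\theta=0$ is good.

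A limit $\theta>0$ of good values is good. Indeed, its inner sheets have extent at least $h$ until the limiting time. So it does not shrink to a point by then, and it is smooth by Theorem \ref{thm:sun}. It therefore suffices to show that, if all of $[0,\theta]$ is good, the inequalities at $\theta$ are strict.

By \eqref{eq:L1}, the Jacobi fields of the segment have $L^1$ norm at most $Cb$. So \eqref{eq:cw} gives
\begin{equation}\label{eq:lip}
|\partial_\theta c_j|\leq C_1b\,|\partial_tc_j|,\qquad|\partial_\theta\ell|\leq C_1b\,|\partial_t\ell|.
\end{equation}
Thus the time at which $\ell$ takes a given value is $C_1b$-Lipschitz in $\theta$. In particular, $\ell=h$ occurs before $\tilde T+C_1b<T+\lambda$. By Proposition \ref{prop:atlas}(b), only (iii) on inner sheets remains to be improved.

Fix a time $t\geq t_2$ with $l=\ell(\theta,t)\geq h$, and an inner sheet with tips $j,j'$. Let $J$ be the interval between $\sigma_jc_j$ and $\sigma_{j'}c_{j'}$ at $(\theta,t)$, so that $|J|\geq l$. Move in a straight line from $(\theta,t)$ to $(0,t')$, where $t'=t-C_1b\theta$. By \eqref{eq:lip} no $c_i$ decreases on the way, so the sheet remains a graph $y(x)$ over $J$. A variation $\dot y$ of a graph with normal part $V$ satisfies $|\dot y|\,|dx|\leq|V|\,ds$. Hence the graphs at $(\theta,t)$ and $(0,t')$ differ by at most $Cb$ in $L^1(J)$.

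By \eqref{eq:ell} and \eqref{eq:lip}, $\tilde T-t'\leq l^2+2C_1b\leq4l^2$. By \eqref{eq:uniform}, the graph at $(0,t')$ has slope at most $\epsilon$ at distance at least $2\epsilon l$ from $\partial J$. In the same region, Lemma \ref{lem:tips}(a) bounds the curvature of the graph at $(\theta,t)$ in terms of $\epsilon$ and $h$, independently of $b$. So by interpolation, for small $b$, this graph has slope at most $2\epsilon$ at distance at least $3\epsilon l$ from $\partial J$.

On the other hand, by Lemma \ref{lem:tips}(b) its slope is at least $1/4$ within distance $h_j$ of the endpoint $\sigma_jc_j$. Hence $h_j\leq3\epsilon l$, and likewise for $j'$. The two end pieces of the sheet therefore have length at most $C\epsilon l$, and the whole sheet has length at most $(1+C\epsilon)|J|$. Since $\epsilon\ll\eta$, this gives (iii) strictly. Taking $l=h$ gives the bound on the widths.
\end{proof}

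\subsection{Proof of Theorem \ref{thm:multi}}
Let tips $1$ and $2$ bound an inner sheet. For small $h$, fix $b$ as in Lemma \ref{lem:fit} and define
\[
\Phi(a)=(c_1-c_2)\big(\gamma^{a,b}(\cdot,t_h(a))\big),\qquad|a|\leq a_0.
\]
This function is smooth, and $|\Phi|\leq C_2$ with $C_2$ independent of $h$. Write $V_i=(\partial_{a_i}\gamma^{a,b})^\perp$. Differentiating the relation $\ell=h$ gives
\[
\partial_{a_i}\Phi=\sum_j\mu_jDc_j(V_i),\qquad\mu=(1,-1,0,\dots,0)-\frac{\partial_t(c_1-c_2)}{\partial_t\ell}\Big(\frac{\partial\ell}{\partial c_j}\Big)_j.
\]
All $\partial\ell/\partial c_j$ are positive, so $\max\{|\mu_1|,|\mu_2|\}\geq1$.

Apply Proposition \ref{prop:main}(A) with $t_*=t_h(a)$ and $\alpha_j=\mu_j/h_j$. Then $(\xi,V_i)=\partial_{a_i}\Phi$, and $\max\{|\alpha_1|,|\alpha_2|\}\geq1/h$. We obtain
\[
|\nabla\Phi(a)|\geq ch^{-1/2}\qquad\text{for all }|a|\leq a_0,
\]
with $c>0$ independent of $h$. But $\Phi-3C_2|a|^2/a_0^2$ has an interior maximum, and there $|\nabla\Phi|\leq6C_2/a_0$. For small $h$ this is a contradiction. \qed

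\section{Clusters with one tip}\label{sec:single}
In this section we prove Theorem \ref{thm:single}. Let $n\geq3$, and suppose that the flow of a continuity point $\gamma_0$ has a Type~II singularity with $m$ tips and no inner sheets. It suffices to derive a contradiction.

\subsection{Setup}
Put $N=mn$, $\delta=1/(2N)$ and $\beta=1+\delta$. Take $\eta\leq\eta_*$ small enough for Proposition \ref{prop:main}(B) in $\R^{n+1}$ and for Lemma \ref{lem:ramp} below. Choose an atlas and $t_1$ as in Proposition \ref{prop:atlas} and Remark \ref{rmk:control}. Define $K_j$ and $\zeta_j$ for $\gamma$, using $t_*=T$.

For each $j$, let $v$ run through an orthonormal basis of the orthogonal complement in $\R^n$ of the axis of tip $j$. This gives $N$ fields $K_j$ and $\zeta_jv^\perp$. By Lemma \ref{lem:dense}, choose $\phi_1,\dots,\phi_N$ whose Jacobi fields at time $t_1$ are $L^1$-close to them. Let $\gamma^a$ be the flow of $\gamma_0+\sum a_i\phi_i$.

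By Proposition \ref{prop:atlas}(b),(c), for small $|a|$ the flow $\gamma^a$ $\eta$-fits the atlas up to its singular time. Its curvature is unbounded, so by Lemma \ref{lem:tips}, $\liminf h_j=0$ for some $j$. Let $B_j\subset\R^N$ be the set of $a$ for which this happens at tip $j$. The sets $B_j$ cover a neighborhood of $0$. The contradiction is therefore given by the following statement.

\begin{prop}\label{prop:null}
Each $B_j$ has measure zero near $0$.
\end{prop}

We prove it for $j=1$.

\subsection{A ramp in one extra direction}
Let $e_z$ be the last coordinate vector of $\R^{n+1}$, and let $z$ be the last coordinate. Let $\bar x$ be the coordinate in the definition of $\zeta_1$. The function $\zeta_1$ is nondecreasing along $S^1$ outside the arc $A<\bar x<2A$. Perturb it slightly and apply Lemma \ref{lem:dense}. We obtain a function $\phi_0$ whose heat flow along $\gamma$ is, at time $t_1$, $C^3$-close to $\zeta_1$ and has positive derivative outside that arc. Let $\gamma^{a,b}$ be the flow starting at
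\[
\Big(\gamma_0+\sum a_i\phi_i,\ b\,\phi_0\Big)\in\I_{n+1}.
\]

Take $\lambda$ small and then $a_0$ small. Let $\mathcal D\subset\R^{N+2}$ be the set of $(a,b,t)$ such that $\gamma^{a,b}$ exists and $\eta$-fits the atlas up to time $t$, and
\begin{equation}\label{eq:domain}
b>0,\qquad|a|<a_0,\quad b<a_0,\quad|t-T|<\lambda,\quad|c_j-c_j^T|<\lambda\ \text{ for all }j.
\end{equation}
By Proposition \ref{prop:atlas}(b), $\mathcal D$ is open.

\begin{lem}\label{lem:ramp}
For $(a,b,t)\in\mathcal D$, one has $k\leq C/b$ up to time $t$, and $0<\langle w_1,e_z\rangle\leq Cb$. Consequently, a subset of $\mathcal D$ on which the inequalities \eqref{eq:domain} hold with fixed margins has compact closure in $\mathcal D$.
\end{lem}
\begin{proof}
The function $f=z/b$ solves $f_t=f_{ss}$. For small $a_0$ it has, at time $t_1$, the properties arranged above, and afterwards $|f|\leq A+2$. After rescaling by $R^{-1}$, the sheet over $1\leq\bar x\leq3A$ converges smoothly to a static segment as $\eta\to0$, by Lemma \ref{lem:tips}. By \ref{Z2} and compactness, if $\eta$ is small and $\zeta_1$ is approximated well enough, then $f_{\bar x}\geq1/4$ at $\bar x=A/2$ and $\bar x=5A/2$ throughout $[t_1,t]$.

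Between these two points the curvature is bounded. On the complementary arc we use the ramp argument of \cite{AG}. There $(f_s)_t=(f_s)_{ss}+k^2f_s$ and $k_t\leq k_{ss}+k^3$. So the maximum principle gives $f_s>0$ and $k\leq Cf_s\leq C/b$, because $|z_s|\leq1$. Since $z$ increases through the tip and $|z|\leq Cb$, the bounds on $\langle w_1,e_z\rangle$ follow. The last statement follows from the curvature bound and Remark \ref{rmk:control}.
\end{proof}

\subsection{Local coordinates}
Let $a'$ denote the $(m-1)(n-1)$ parameters attached to $\zeta_2,\dots,\zeta_m$. Define
\[
\Psi:\mathcal D\to e^\perp\times\R^{N+2-n},\qquad\Psi=\big(w_1;\ c_1,\dots,c_m,\ a',\ t\big).
\]
Here $e^\perp\subset\R^{n+1}$ has dimension $n$, so the source and the target have the same dimension.

\begin{lem}\label{lem:inverse}
The map $\Psi$ is a local diffeomorphism, and $\|D\Psi^{-1}\|\leq C|w_1|^{-\delta}$.
\end{lem}
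\begin{proof}
Take a covector $(\omega',\mu,\nu)$ on the target, dual to $w_1$, $(c_j)$ and $(a',t)$. Let $\vartheta$ be its pullback. Let $\xi$ be the adjoint field \eqref{eq:final} with $t_*=t$, $h_1\omega=\omega'$ and $h_j\alpha_j=\mu_j$.

Consider the parameter $b$ and the parameters $a_i$ outside $a'$. The corresponding components of $\vartheta$ are the pairings of $\xi$ with their Jacobi fields. For small $\lambda$ and $a_0$, these fields are $L^1$-close at time $t_1$ to the test fields of situation (B); the parameter $b$ supplies $\zeta_1e_z^\perp$. Proposition \ref{prop:main} gives
\[
h_1^\delta\big(|\omega'|+|\mu|\big)+\sup|\xi(\cdot,t_1)|\leq C|\vartheta|.
\]
Each remaining component of $\vartheta$ has the form $\nu_i+(\xi,V)$, where $V(t_1)$ is bounded in $L^1$; for the variable $t$ one has $V=\kappa$. So $|\nu|\leq C|\vartheta|$ as well. Since $|w_1|$ is comparable to $h_1$, the lemma follows.
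\end{proof}

\subsection{Proof of Proposition \ref{prop:null}}
Call a point of $\mathcal D$ \emph{central} if it satisfies \eqref{eq:domain} with $a_0/2$ and $\lambda/2$ in place of $a_0$ and $\lambda$. Consider a path in the target that starts at the image of a central point and stays in $\{\langle w,e_z\rangle>0\}$. Suppose that its weighted length $\int|w|^{-\delta}|d\Psi|$ is less than a small constant. Then it lifts uniquely to $\mathcal D$. Indeed, by Lemma \ref{lem:inverse} the length of a partial lift is at most $C$ times the weighted length. By Lemma \ref{lem:ramp}, $b$ is bounded below along it. So the lift stays in a compact subset of $\mathcal D$.

Fix a small $h_0>0$, and let $h<h_0$. Let $a\in B_1$ be close to $0$, in a neighborhood independent of $h$. By Proposition \ref{prop:atlas}(c) and smooth dependence, there are a time $t$ and a very small $b>0$ such that $(a,b,t)$ is central and $|w_1|<h$. From this point, lift the following three segments in turn:
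\begin{enumerate}
\item move $w$ to $he_z$, keeping the other coordinates fixed;
\item move the other coordinates to a nearest point $q$ of $h\mathbb Z^{N+2-n}$;
\item move $w$ from $he_z$ to $h_0e_z$.
\end{enumerate}
The first two have weighted length at most $Ch^{1-\delta}$, and the third has weighted length at most $Ch_0^{1-\delta}$. Let $P$ be the point reached after the second segment, and $P'$ the final point. The $a$-coordinate of $P$ is within $Ch^{1-\delta}$ of $a$.

We count the possible points $P$. There are at most $Ch^{-(N+2-n)}$ choices of $q$. At $P'$ we have $b\geq h_0/C$, so $P'$ lies in a compact subset of $\mathcal D$ that does not depend on $h$. On this set the local diffeomorphism $\Psi$ has bounded multiplicity. So there are boundedly many $P'$ for each $q$, and $P'$ determines $P$ by uniqueness of lifts.

Thus, near $0$, the set $B_1\subset\R^N$ is covered by $Ch^{-(N+2-n)}$ balls of radius $Ch^{1-\delta}$. Their total volume is at most
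\[
Ch^{n-2-N\delta}=Ch^{n-5/2}.
\]
Since $n\geq3$, this tends to zero with $h$. Proposition \ref{prop:null} and Theorem \ref{thm:single} follow. \qed

\section{Type I singularities}\label{sec:closed}
In this section we prove Theorem \ref{thm:closed}. Let $\gamma_0\notin\mathcal R_n$ develop a Type~I singularity at $p$, and put $\Gamma=(\gamma-p)/r$. By Theorem \ref{thm:sun}, no limit of $\Gamma$ is a simple circle. So by \ref{K4} every limit $\Sigma$ has turning number at least two.

\subsection{Unstable directions}
If $V$ is a Jacobi field, then $V/r$ solves the linearized rescaled flow. On a closed shrinker $\Sigma$ this is $v_\tau=\mathcal Lv$, where
\[
\mathcal Lv=\nabla_s^2v-\langle\Sigma,\Sigma_s\rangle\nabla_sv+\langle v,\kappa\rangle\kappa+v.
\]
The operator $\mathcal L$ is self-adjoint for the Gaussian weight, and $\mathcal Lq^\perp=q^\perp$ for constant vectors $q$. By \ref{K4}, we can fix $0<\delta<\delta'<1$ that are not eigenvalues on any closed shrinker. Expansion in eigenfunctions then gives:
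\begin{equation}\label{eq:liouville}
\text{a solution on $\Sigma\times\R$ bounded by $Ce^{\delta\tau}$, or by $Ce^{\delta'\tau}$, vanishes.}
\end{equation}
Call a Jacobi field on $[0,T)$ \emph{slow} if $\sup|V|/r=O(e^{\delta\tau})$.

\begin{lem}\label{lem:slow}
The slow Jacobi fields have codimension at least $n+2$.
\end{lem}
\begin{proof}
Let $\Gamma(\tau_i)\to\Sigma$. On normal fields in the plane of $\Sigma$, $\mathcal L$ is a periodic Sturm--Liouville operator. Its eigenfunctions $q^\perp$ with eigenvalue $1$ have at least four zeros. By oscillation theory, it has at least four eigenvalues that are at least $1$, counted with multiplicity. Constant vectors orthogonal to the plane give $n-2$ more. Let $E$ be an $(n+2)$-dimensional space spanned by such eigenfields.

By Lemma \ref{lem:dense}, there are $(n+2)$-dimensional spaces of Jacobi fields whose values at $\tau_i$ converge to $E$. If the lemma fails, each contains a nonzero slow field $V_i$. Normalize $v_i=V_i/r$ to have sup norm $1$ at $\tau_i$. The function $e^{-\delta'(\tau-\tau_i)}\sup|v_i(\tau)|$ attains its maximum over $\tau\geq\tau_i$ at some $\tau_i'$. If $\tau_i'-\tau_i\to\infty$, normalizing at $\tau_i'$ gives a limit that contradicts \eqref{eq:liouville}. So these maxima are bounded.

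The $v_i$ therefore subconverge to a solution on $\Sigma\times[0,\infty)$ of size $O(e^{\delta'\tau})$, with nonzero initial value in $E$. This is impossible, since $\delta'<1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:closed}}
By \ref{K4}, the limit $\Theta$ of Huisken's quantity takes countably many values. So if the theorem fails, the curves in question with one value of $\Theta$ are dense in a nonempty open set. Let $\gamma_0$ be one of them in that set. Given a smooth $\phi$, choose such curves $\gamma_0^i$ with $i(\gamma_0^i-\gamma_0)\to\phi$. Since $\gamma$ shrinks to a point, their singular times and points satisfy $T_i\to T$ and $p_i\to p$. Let $\Gamma^i$ be their rescaled flows about $(p_i,T_i)$, and put
\[
\mu_i=i^{-1}+|T_i-T|+|p_i-p|.
\]

Fix a rescaled time $\tau_0$ corresponding to some $t>0$. Write $\Gamma^i(\tau)$ as a normal graph over $\Gamma(\tau)$, with $C^{2,1/2}$ norm $D_i(\tau)$. We do this on the maximal interval starting at $\tau_0$ on which $D_i$ is at most a small fixed constant. Then $D_i(\tau_0)\leq C\mu_i$. By parabolic estimates, $D_i$ grows by at most a fixed factor in unit time.

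Let $e^{-\delta\tau}D_i(\tau)$ attain its maximum on this interval at $\tau_i$. We claim that $\tau_i$ is bounded. Suppose instead that $\tau_i\to\infty$ along a subsequence.

If $D_i(\tau_i)\to0$, the interval extends arbitrarily far beyond $\tau_i$. The graph functions divided by $D_i(\tau_i)$ then subconverge to a nonzero solution that contradicts \eqref{eq:liouville}.

Suppose that $D_i(\tau_i)$ stays away from zero. At each fixed $\tau$, Huisken's quantity for $\Gamma^i$ converges to that for $\Gamma$, and all these quantities decrease to $\Theta$. So their drop over $[\tau_i-1,\tau_i]$ tends to zero. On this interval both flows therefore subconverge smoothly to stationary curves, and $D_i(\tau_i-1)/D_i(\tau_i)\to1$. But by maximality this ratio is at most $e^{-\delta}$. This proves the claim.

Hence $D_i(\tau)\leq C\mu_ie^{\delta\tau}$ on intervals that exhaust $[\tau_0,\infty)$. Divide by $\mu_i$ and pass to the limit. We find that
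\[
c\,V_\phi+c'\kappa+q^\perp\quad\text{is slow for some }(c,c',q)\neq0,
\]
where $V_\phi$ is the Jacobi field generated by $\phi$. The fields $\kappa/r$ and $q^\perp/r$ have size comparable to $e^{2\tau}$ and $|q|e^\tau$, so $c\neq0$. Since $\phi$ was arbitrary, the slow fields have codimension at most $n+1$. This contradicts Lemma \ref{lem:slow}. \qed

\end{document}
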